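\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\N}{\mathbb N}
\newcommand{\sy}[1]{\langle #1\rangle}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{PROP}[TEO]{Proposition}
\newtheorem{COR}[TEO]{Corollary}
\newtheorem{LEMMA}[TEO]{Lemma}
\theoremstyle{definition}
\newtheorem{DEF}[TEO]{Definition}
\newtheorem{REM}[TEO]{Remark}

\begin{document}

\title{Exchange rings and the unstable range of $K_1$}
\author{Claude}
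\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group $K_1$ of an exchange ring need not be generated by the classes of units. More precisely, over every countable field we construct a simple, stably finite exchange algebra $S$ such that the images of $\GL_1(S),\GL_2(S),\dots$ in $K_1(S)$ form a strictly ascending chain. The idempotents required by the exchange property are adjoined by universal localization of hereditary algebras.
\end{abstract}

\maketitle

\section*{Introduction}

For many rings with a large supply of idempotents, every element of $K_1$ is the class of a unit. For example, Menal and Moncasi \cite{MM} proved this for unit-regular rings and for regular right self-injective rings. More generally, Ara, Goodearl, O'Meara and Raphael \cite{AGOR} showed that the natural map $\GL_1(S)\to K_1(S)$ is surjective for every \emph{separative} exchange ring $S$. In fact, every invertible matrix over such a ring can be diagonalized by elementary operations. Separativity is the cancellation law
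$$A\oplus A\cong A\oplus B\cong B\oplus B\ \Longrightarrow\ A\cong B$$
for finitely generated projective modules, see \cite{AGOP}.

These results leave open whether $\GL_1(S)\to K_1(S)$ is surjective for all exchange rings. To our knowledge the literature contains no counterexample. Indeed, a counterexample cannot be separative, and the existence of a non-separative exchange ring is listed as an open problem in \cite{AGOP,A}.

We answer the question in the negative. Surjectivity fails even for simple rings, and it is not restored by allowing matrices of any fixed size.

\medskip

{\bf Theorem~\ref{main}.} \emph{Let $k$ be a countable field. There is a countable, simple, stably finite exchange $k$-algebra $S$ with the following property: for every $n\ge1$ there is a matrix in $\GL_{n+1}(S)$ whose class in $K_1(S)$ is not represented by any matrix in $\GL_n(S)$.}

\medskip

The matrices come from isomorphisms $P^{n+1}\oplus A\cong P^{n+1}\oplus B$, which we adjoin by a construction of Bergman \cite{Be}. The modules $A$ and $B$ vanish in $S$, but they record an index. What has to be shown is that the exchange property can be forced without creating an isomorphism of the same index for $P^n$.

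Given an element $x$ of a hereditary algebra, we adjoin an exchange idempotent for $x$ by universal localization at a single module $T$. Following Schofield \cite{S2}, we study the projective modules over the localization through the submodules of $T$. The new classes turn out to carry a degree, and in degree zero they can be expressed by old ones. This requires that we identify projective modules which are fibres of a common family, and we show that this homotopy condition passes to the localization (Theorem~\ref{step}).

Our result concerns exchange rings. It does not decide the corresponding questions for von Neumann regular rings or for $C^*$-algebras of real rank zero.

\section{Preliminaries}

\subsection*{I. Notation.}
We fix a countable field $k$. Algebras are countable $k$-algebras with identity, but homomorphisms need not preserve the identity. Modules are right modules, and \emph{hereditary} means right hereditary. We write $\proj R$ for the category of finitely generated projective $R$-modules, and $V(R)$ for the monoid of its isomorphism classes. A homomorphism $\varphi:R\to R'$ induces a functor $-\otimes_R\varphi(1)R':\proj R\to\proj R'$, and we often use the same letter for a module and for its image. All monoids are commutative.

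Over a hereditary algebra, finitely generated submodules of finitely presented modules are finitely presented. Moreover, the kernel of a map in $\proj R$ is a direct summand, and every module in $\proj R$ is a finite direct sum of finitely generated right ideals. We will also use the following observation.
\begin{equation}\label{split}
\text{If $f$ is a split monomorphism, then } \Coker\big((f,g):X\to Y\oplus Z\big)\cong \Coker f\oplus Z.
\end{equation}

\subsection*{II. Exchange rings.}
By \cite[Theorem 2.1]{N}, a ring $S$ is an \emph{exchange ring} if and only if for every $x\in S$ there is an idempotent $e\in xS$ with $1-e\in(1-x)S$. This property clearly passes to factor rings.

\subsection*{III. Universal localization.}
Let $A$ be a hereditary algebra, let $\sigma$ be a monomorphism in $\proj A$, and let $T=\Coker\sigma$. We denote by $A_T$ the universal localization of $A$ at $\sigma$, see \cite[Chapter 4]{S1}, and by
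$$\Xcal_T=\{X\mid \Hom_A(T,X)=0=\Ext^1_A(T,X)\}$$
the perpendicular category.

\begin{TEO}\label{ul}
\begin{enumerate}
\item \cite[Proposition 1.7]{AA} Restriction identifies the category of $A_T$-modules with $\Xcal_T$. Hence $X\to X\otimes_AA_T$ is the $\Xcal_T$-reflection of $X$.
\item \cite[Theorem 5.3]{BD} The algebra $A_T$ is hereditary.
\end{enumerate}
\end{TEO}

Let $\Wcal$ be the class of modules having a finite filtration with all factors isomorphic to $T$. If $\End_A(T)$ is a field, then $\Wcal$ is closed under kernels \cite[1.2]{Ri}. The next lemma is a special case of the results in \cite{S2}. We include a proof.

\begin{LEMMA}\label{models}
Assume that $\End_A(T)$ is a field and that $\Hom_A(T,A)=0$. Let $X,X'$ be finitely presented modules with $\Hom_A(T,X)=0=\Hom_A(T,X')$.
\begin{enumerate}
\item $X\otimes_AA_T$ is the union of a chain $X=X_0\subseteq X_1\subseteq\cdots$ whose factors are $T$ or $0$, and it is the $\Xcal_T$-reflection of every $X_i$.
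\item If $X\otimes_AA_T\cong X'\otimes_AA_T$, then $X$ and $X'$ embed in a module $Z$ such that $Z/X$ and $Z/X'$ belong to $\Wcal$.
\item Every $Q\in\proj A_T$ is isomorphic to $Y\otimes_AA_T$, where $\Hom_A(T,Y)=0$, and $Y$ is a finitely generated submodule of a module $Z$ having a finitely generated free submodule $G$ with $Z/G\in\Wcal$.
\end{enumerate}
\end{LEMMA}

\begin{proof}
(1) Suppose that $\Hom_A(T,X_i)=0$ and that $0\to X_i\to X_{i+1}\to T\to0$ does not split. Then $\Hom_A(T,X_{i+1})=0$, and the class of this sequence vanishes in $\Ext^1_A(T,X_{i+1})$. The groups $\Ext^1_A(T,X_i)$ are countable, so we can choose the chain in such a way that each of their elements eventually vanishes. The union then lies in $\Xcal_T$, because $\Hom_A(T,-)$ and $\Ext^1_A(T,-)$ commute with direct limits. It is the reflection of every $X_i$, because all maps $\Hom_A(X_{i+1},W)\to\Hom_A(X_i,W)$ with $W\in\Xcal_T$ are bijective.

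(2) Identify the two unions, and choose $i,j,l$ with $X'\subseteq X_i\subseteq X'_j\subseteq X_l$. Then $X_i/X'$ is the kernel of the map $X'_j/X'\to X_l/X_i$ in $\Wcal$. So we can take $Z=X_i$.

(3) Let $G$ be a finitely generated free $A$-module such that $Q$ is a direct summand of $G\otimes_AA_T=\bigcup G_i$. Then $Q$ is the cokernel of an endomorphism $f$ of $\bigcup G_i$. Choose $i$ with $f(G)\subseteq G_i$, and set $C=G_i/f(G)$. By (1), $C\otimes_AA_T\cong Q$. Let $Y$ be the image of $C$ in $Q$. It is contained in some $G_j$. The composition $C\otimes_AA_T\to Y\otimes_AA_T\to Q$ is bijective and its first map is surjective, so $Y\otimes_AA_T\cong Q$.
\end{proof}

We will further need Bergman's construction of universal isomorphisms.

\begin{TEO}\cite[\S5]{Be}\label{bergman}
Let $R$ be a hereditary algebra, let $P,Q\in\proj R$ be non-zero, and let $R'$ be the $k$-algebra obtained from $R$ by adjoining a universal isomorphism $P\cong Q$. Then $R'$ is hereditary, and $V(R')$ is the quotient of $V(R)$ by the relation $[P]=[Q]$.
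\end{TEO}

Both constructions commute with extension of the ground field.

\subsection*{IV. Families of projective modules.}
Let $F=k(t)$, and let $O\subseteq F$ be the ring of functions that are regular at $0$ and at $1$. We write $R_F=R\otimes_kF$ and $R_O=R\otimes_kO$. An $R_O$-module $L$ has a generic fibre $L_F=L\otimes_OF$ and two special fibres $L(a)=L/(t-a)L$, $a\in\{0,1\}$. The latter are $R$-modules.

\begin{LEMMA}\label{lattices}
Let $R$ be hereditary.
\begin{enumerate}
\item Let $N\in\proj R_F$, $u\in N$, and let $\beta:N\to R_F$ be a homomorphism with $\beta(u)\in R_O$. Then $N=L_F$ for some submodule $L\in\proj R_O$ with $u\in L$ and $\beta(L)\subseteq R_O$.
\item If $L,L'\in\proj R_O$ and $L_F\cong L'_F$, then $L(a)\cong L'(a)$ for $a=0,1$.
\end{enumerate}
\end{LEMMA}

\begin{proof}
The ring $R[t]$ and its central localizations have right global dimension at most two. So over these rings, kernels of maps between projective modules are projective.

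(1) Choose a split monomorphism $\gamma:N\to R_F^n$, scaled so that $\gamma(u)\in R_O^n$. We regard $N$ as a direct summand of $R_F^{n+1}$ by means of $(\beta,\gamma)$. Then $N$ is the kernel of a matrix, which we may take to have entries in $R_O$. Thus $L=N\cap R_O^{n+1}$ is projective, and it satisfies $L_F=N$, $u\in L$ and $\beta(L)\subseteq R_O$. Write $L$ as a summand of a free module. Since $L_F$ is finitely generated, $L$ lies in a finite subsum, and so it is finitely generated.

(2) We use elementary modifications of lattices. Localize $O$ at $\pi=t-a$. We may assume that $\pi^mL'\subseteq L\subseteq L'$, and we argue by induction on $m$, the case $m=0$ being trivial. The module $L''=\{y\in L'\mid \pi y\in L\}\cong L\cap\pi L'$ is the kernel of a map $L\oplus L'\to L'$, so it is projective. The map $L(a)\to L'(a)$ has kernel $\pi L''/\pi L\cong L''/L$ and image $L/\pi L''$. Both belong to $\proj R$, and their direct sum is isomorphic to $L(a)$. Hence $L''$ is finitely generated, and the exact sequence
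$$0\to L/\pi L''\to L''(a)\to L''/L\to0$$
shows that $L''(a)\cong L(a)$. Finally, $\pi^{m-1}L'\subseteq L''$.
\end{proof}

\begin{DEF}\label{admissible}
A \emph{ranked monoid} is a monoid $M$ together with a homomorphism $\rho:M\to\frac1m\N$ for some $m\ge1$. Let $\psi:V(R)\to M$ be a homomorphism to a ranked monoid. We call $\rho\psi(P)$ the \emph{rank} of $P\in\proj R$. The pair $(R,\psi)$ is \emph{admissible} if $R$ and $R_F$ are hereditary and
\begin{equation}\tag{H}\label{H}
\psi(L(0))=\psi(L(1))\quad\text{for all } L\in\proj R_O.
\end{equation}
\end{DEF}

\begin{REM}\label{criterion}
By Lemma~\ref{lattices}(2), it suffices to verify \eqref{H} for a family of modules $L$ whose generic fibres generate the monoid $V(R_F)$.
\end{REM}

\begin{PROP}\label{iso}
Let $(R,\psi)$ be admissible with values in $M$. Extend $\psi$ to a map $V(R\times k^r)=V(R)\oplus\N^r\to M\oplus\N^r$ by the identity on $\N^r$, and assign non-negative rational ranks to the $r$ new generators. Let $P,Q\in\proj(R\times k^r)$ have the same rank $s>0$. Let $R'$ be obtained from $R\times k^r$ by adjoining a universal isomorphism $P\cong Q$, and let $M'$ be the quotient of $M\oplus\N^r$ by the relation $\psi(P)=\psi(Q)$. Then the following statements hold.
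\begin{enumerate}
\item $\psi$ induces an admissible pair $(R',\psi')$ with values in $M'$.
\item The map $M\oplus\N^r\to M'$ is bijective on elements of rank less than $s$.
\end{enumerate}
\end{PROP}

\begin{proof}
(1) Apply Theorem~\ref{bergman} over $k$ and over $F$. It shows that $R'$ and $R'_F$ are hereditary and that $\psi'$ is defined. It also shows that $V(R'_F)$ is generated by $V(R_F)$ and the $r$ new modules. By Lemma~\ref{lattices}(1), every module in $\proj R_F$ is the generic fibre of a module in $\proj R_O$, and the new modules are defined over $k$. So Remark~\ref{criterion} applies.

(2) The relation preserves the rank, and it can only be applied to elements of rank at least $s$.
\end{proof}

\section{Idempotents arising from universal localization}

In this section we adjoin an exchange idempotent for a single element. Fix an admissible pair $(R,\psi)$ with values in $M$, and an element $x\in R$. Set $x_1=x$ and $x_2=1-x$, and let $\Lcal_i$ be the set of finitely generated right ideals containing $x_i$.

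For $N\in\Lcal_1$ and $N'\in\Lcal_2$, the sum map $N\oplus N'\to R$ is split by $1\mapsto(x_1,x_2)$. Hence
\begin{equation}\label{cap}
N\oplus N'\cong R\oplus(N\cap N')\qquad\text{and}\qquad (N\oplus N')/(x_1,x_2)R\cong N\cap N'.
\end{equation}

\begin{TEO}\label{step}
Assume that $N\cap N'$ has positive rank for all $N\in\Lcal_1$ and $N'\in\Lcal_2$. Then there are an admissible pair $(R',\psi')$ with values in $M'$, a homomorphism $\varphi:R\to R'$, and a rank-preserving embedding $M\subseteq M'$ such that
\begin{enumerate}
\item $\psi'$ extends $\psi$;
\item every element of rank zero in $M'$ lies in $M$;
\item there is an idempotent $e\in\varphi(x)R'\varphi(1)$ with $\varphi(1)-e\in\varphi(1-x)R'\varphi(1)$.
\end{enumerate}
\end{TEO}

We keep the assumption of the theorem until the end of the section. It implies $x_1x_2\ne0$, for otherwise $x_1R\cap x_2R=0$.

\subsection*{I. The monoid.}
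We begin with a version of the Steinitz isomorphism.

\begin{LEMMA}\label{steinitz}
If $N_1,N_2\in\Lcal_1$ and $N_1',N_2'\in\Lcal_2$, then
$$(N_1\cap N_1')\oplus(N_2\cap N_2')\cong(N_1\cap N_2')\oplus(N_2\cap N_1').$$
\end{LEMMA}

\begin{proof}
Let $g=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\-x&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\in\GL_2(k[x])$ act on $R^2$ from the left. It is congruent to the identity modulo $x$, so it maps $N_1\oplus N_2$ onto itself. It is congruent to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ modulo $1-x$, so it maps $N_1'\oplus N_2'$ onto $N_2'\oplus N_1'$. Now intersect.
\end{proof}

Let $\widetilde M$ be the direct sum of $M$, placed in degree $0$, and the free monoid on symbols $\sy N_1$ of degree $1$ for $N\in\Lcal_1$, and $\sy{N'}_2$ of degree $-1$ for $N'\in\Lcal_2$. In an element of degree zero we can match the symbols in pairs and replace each pair $\sy N_1+\sy{N'}_2$ by $\psi(N\cap N')$. By Lemma~\ref{steinitz}, the result does not depend on the matching. We thus obtain a homomorphism $\ev:\widetilde M_0\to M$.

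Declare two elements $y,y'\in\widetilde M$ of the same degree to be equivalent if $\ev(y+w)=\ev(y'+w)$ for all $w$ of the opposite degree. This is a congruence, and we let $M'$ be the quotient. Note that $\ev$ identifies the degree zero part of $M'$ with $M$. Note also that it is enough to test with those $w$ which are sums of symbols of one kind.

The rank takes discrete values, so the minimal rank $r_i$ of a member of $\Lcal_i$ exists. Let $r_0$ be the rank of $R$. By \eqref{cap} and our assumption, $r_1+r_2>r_0$. Choose rational numbers $s_i<r_i$ with $s_1+s_2=r_0$, and set $\rho(\sy N_i)=\rho\psi(N)-s_i>0$. By \eqref{cap}, $\ev$ preserves the rank. So $M'$ is a ranked monoid, and it satisfies statement (2) of Theorem~\ref{step}.

It is convenient to set $\sy N_\emptyset=\psi(N)$ and $\sy R_{\{1,2\}}=0$. Then $\sy N_I\in M'$ is defined for all finitely generated right ideals $N$ and all $I\subseteq\{i\mid x_i\in N\}$. With $\varepsilon_1=\sy R_2$ and $\varepsilon_2=\sy R_1$ we have
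\begin{equation}\label{drop}
\sy N_I+\varepsilon_i=\sy N_{I\setminus\{i\}}\qquad\text{for } i\in I.
\end{equation}

\subsection*{II. The module $T$.}
Consider the algebra
$$A=\begin{pmatrix}R&R&R\\0&k&0\\0&0&k\end{pmatrix}.$$
An $A$-module is a triple $X=(X_0;X_1,X_2)$ consisting of an $R$-module $X_0$ and two vector spaces, together with $k$-linear maps $X_0\to X_i$. A projective $R$-module $N$ induces the projective $A$-module $\widetilde N=(N;N,N)$. There are two further projective modules $E_1=(0;k,0)$ and $E_2=(0;0,k)$, and a map $E_i\to\widetilde N$ is the same as an element of $N$.

In a right ideal of $A$, the component $X_0$ is projective and the structure maps are injective. Such a module is the direct sum of $\widetilde X_0$ and copies of $E_1$ and $E_2$. Hence $A$ is hereditary, and so is $A_F$.

Let $\sigma=(\sigma_1,\sigma_2):E_1\oplus E_2\to\widetilde R$ be given by the elements $x_1,x_2$, and set
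$$T=\Coker\sigma=(R;\,R/kx_1,\,R/kx_2).$$
Since $x_1+x_2=1$, we have $\Hom_A(T,A)=0$. An endomorphism of $T$ is left multiplication by some $r\in R$ with $rx_i=\lambda_ix_i$ and $\lambda_i\in k$. Then $r=\lambda_1x_1+\lambda_2x_2$, whence $(\lambda_1-\lambda_2)x_1x_2=0$. Thus $\End_A(T)=k$, and Lemma~\ref{models} applies. The same holds over $F$.

Let $X=(N;X_1,X_2)$ be a finitely generated submodule of $T$. Put $I=\{i\mid x_i\in N\}$ and $m_i=\dim_k\Coker(N\to X_i)$. Then
\begin{equation}\label{shape}
X\cong\Coker\Big(\bigoplus_{i\in I}E_i\to\widetilde N\Big)\oplus E_1^{m_1}\oplus E_2^{m_2},
\end{equation}
where the map is given by the elements $x_i$. We define
$$[X]=\sy N_I+m_1\varepsilon_1+m_2\varepsilon_2\in M'.$$
In particular, $[0]=[T]=0$.

For a line $\ell\subseteq k^2$, both $T\otimes\ell$ and $T\otimes(k^2/\ell)$ are isomorphic to $T$, uniquely up to a scalar. So $[-]$ is defined on their finitely generated submodules as well. The following lemma is the heart of the argument.

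\begin{LEMMA}\label{square}
Let $Y$ be a finitely generated submodule of $T^2=T\otimes k^2$. For a line $\ell\subseteq k^2$, let $Y_\ell=Y\cap(T\otimes\ell)$, and let $Y^\ell$ be the image of $Y$ in $T\otimes(k^2/\ell)$. Then $[Y_\ell]+[Y^\ell]$ does not depend on $\ell$.
\end{LEMMA}

\begin{proof}
Write $Y=(N;Y_1,Y_2)$ with $N\subseteq R^2$, and let the right ideals $N_\ell$ and $N^\ell$ be the $R$-components of $Y_\ell$ and $Y^\ell$. The sequence $0\to N_\ell\to N\to N^\ell\to0$ is exact and splits. Let
$$H_i=\{a\in k^2\mid x_ia\in N\},$$
so that $x_iH_i$ is the kernel of $N\to Y_i$. Let $m_i$ be the dimension of the cokernel of this map. Define
$$v_\ell=\sy{N_\ell}_{\{i\,\mid\,\ell\subseteq H_i\}}+\sy{N^\ell}_{\{i\,\mid\, H_i\not\subseteq\ell\}}.$$
By the snake lemma, the two cokernels for $Y_\ell$ and $Y^\ell$ have total dimension $m_i+1$ if $x_i\in N^\ell$ and $H_i\subseteq\ell$. Otherwise they have total dimension $m_i$. So \eqref{drop} yields
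$$[Y_\ell]+[Y^\ell]=v_\ell+m_1\varepsilon_1+m_2\varepsilon_2.$$
It remains to show that $v_\ell$ is independent of $\ell$. Up to exchanging the indices $1$ and $2$, there are five cases.

(i) $H_1=H_2=0$. Then $v_\ell=\psi(N_\ell)+\psi(N^\ell)=\psi(N)$.

(ii) There is a non-zero $b\in H_1\cap H_2$. Then $Rb\subseteq N$. Let $\bar N=N^{kb}$ and $I=\{i\mid H_i=k^2\}$. For $\ell=kb$ we get $v_\ell=\sy R_{\{1,2\}}+\sy{\bar N}_I$. For every other line we have $N_\ell=\bar N$ and $N^\ell=R$, and we get the same two summands in the opposite order.

(iii) $H_1=ka$ with $a\ne0$, and $H_2=0$. Then $v_\ell$ has degree $1$. Let $N'\in\Lcal_2$, and set $Q=(N\oplus N')/(x_1a,x_2)R$. We use \eqref{cap}. If $a\in\ell$, then $Q$ has a submodule $N_\ell\cap N'$ with quotient $N^\ell$. If $a\notin\ell$, then $Q$ has a submodule $N_\ell$ with quotient $N^\ell\cap N'$. In both cases $\ev(v_\ell+\sy{N'}_2)=\psi(Q)$.

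(iv) $H_1=k^2$ and $H_2=0$. Then $v_\ell=\sy{N_\ell}_1+\sy{N^\ell}_1$. Let $\ell=ka$ and $\ell'=kb$ be distinct lines, let $N',N''\in\Lcal_2$, and set $Q=N\cap(N'a\oplus N''b)$. Clearly $Q\cap Ra\cong N_\ell\cap N'$. If $ya+zb\in N$ and $z\in N''$, then $x_2ya+zb\in Q$. So the projection of $Q$ to the coordinate $b$ is $N^\ell\cap N''$. This shows that $\ev(v_\ell+\sy{N'}_2+\sy{N''}_2)=\psi(Q)$. Exchanging the roles of $a$ and $b$ gives the same value for $\ell'$.

(v) $H_1$ and $H_2$ are distinct lines. Choose non-zero vectors $a\in H_1$ and $b\in H_2$, and set $u=x_1a+x_2b\in N$. We claim that $N/uR$ is projective and that
\begin{equation}\label{claim}
\psi(N/uR)=v_{H_1}.
\end{equation}
Let $\ell=H_1$. Choose a section $z\mapsto h(z)a+zb$ of $N\to N^\ell$, where $h:N^\ell\to R$ is linear. Since $x_2b\in N$, we have $h(x_2)\in N_\ell$. Under the resulting isomorphism $N\cong N_\ell\oplus N^\ell$, the element $u$ becomes $(x_1-h(x_2),x_2)$. Consider the $R_O$-module
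$$L=\big((N_\ell\oplus N^\ell)\otimes_kO\big)\big/\big(x_1-t\,h(x_2),\,x_2\big)R_O.$$
It is projective, because the map $(y,z)\mapsto y+t\,h(z)+z$ sends the displayed element to $1$. Its special fibres are $L(1)\cong N/uR$ and $L(0)\cong N_\ell\cap N^\ell$. Since $v_\ell=\sy{N_\ell}_1+\sy{N^\ell}_2=\psi(N_\ell\cap N^\ell)$, the claim follows from \eqref{H}.

By symmetry, $\psi(N/uR)=v_{H_2}$ as well. If $\ell$ is any other line, choose $a$ and $b$ with the same image in $k^2/\ell$. Then $N^\ell=R$ and $N=N_\ell\oplus uR$. So $v_\ell=\psi(N_\ell)=\psi(N/uR)$, and \eqref{claim} completes the proof.
\end{proof}

A \emph{series} of length $n$ for a finitely presented $A$-module $X$ is a sequence of homomorphisms
$$f_1:X\to T,\quad f_2:\Ker f_1\to T,\quad\dots,\quad f_n:\Ker f_{n-1}\to T$$
with $\Ker f_n=0$. Zero maps are allowed, and the zero module has a series of length $0$. The \emph{value} of the series is $\sum_j[\operatorname{Im}f_j]\in M'$. We denote by $\Fcal$ the class of modules admitting a series. Series can be concatenated and restricted, so $\Fcal$ is closed under extensions and under finitely generated submodules.

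\begin{PROP}\label{additive}
All series of a module $X\in\Fcal$ have the same value $[X]$. The function $[-]$ is additive on short exact sequences in $\Fcal$, and it vanishes on $\Wcal$. Moreover, $\proj A\subseteq\Fcal$, with $[E_i]=\varepsilon_i$ and $[\widetilde N]=\psi(N)$ for $N\in\proj R$.
\end{PROP}

\begin{proof}
Take two series of lengths $n$ and $m$. We use induction on $n+m$. If one of the lengths is zero, then $X=0$. Otherwise let $f,f'$ be the first maps, with kernels $Z,Z'$. The two series restrict to series for $Z\cap Z'$ of lengths $n-1$ and $m-1$, which have the same value $v$ by induction.

Now $Z$ has a series of length $n-1$, and it also has a series of length $m$ starting with $f'|_Z$. By induction, the first series of $X$ therefore has the value $[f(X)]+[f'(Z)]+v$. Similarly, the second has the value $[f'(X)]+[f(Z')]+v$. These agree by Lemma~\ref{square}, applied to the image of $(f,f'):X\to T^2$ and the two coordinate lines.

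Additivity follows by concatenating series, and $[T]=0$. The modules $E_i$ embed in $T$, which gives $[E_i]=\varepsilon_i$. Let $N$ be a finitely generated right ideal and $I=\{i\mid x_i\in N\}$. The natural map $\widetilde N\to T$ has kernel $\bigoplus_{i\in I}E_i$, and its image has class $\sy N_I$. So $[\widetilde N]=\psi(N)$ by \eqref{drop}. The general case follows by taking direct sums.
\end{proof}

\subsection*{III. Proof of Theorem~\ref{step}.}
Set $R'=A_T$, and let $\varphi$ be induced by the inclusion of $R$ in the upper left corner of $A$. By Theorem~\ref{ul}, the algebras $R'$ and $R'_F$ are hereditary.

We have $\sigma_i=x_i\alpha_i$, where $\alpha_i:E_i\to\widetilde R$ is given by $1\in R$. Let $\tau_1,\tau_2$ be the components of $\sigma^{-1}$ over $R'$. Then $\sigma_1\tau_1$ and $\sigma_2\tau_2$ are complementary idempotents in $\varphi(1)R'\varphi(1)$. So $e=\sigma_1\tau_1$ satisfies (3).

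By Lemma~\ref{models}(3), every $Q\in\proj R'$ is isomorphic to $X\otimes_AR'$ for some $X\in\Fcal$ with $\Hom_A(T,X)=0$. Set $\psi'(Q)=[X]$. This is well defined by Lemma~\ref{models}(2) and Proposition~\ref{additive}. It gives a homomorphism $V(R')\to M'$ extending $\psi$, so (1) holds. We have already seen (2), and only condition \eqref{H} remains to be proved.

For $N\in\Lcal_i$, the map $E_i\to\widetilde N$ given by $x_i$ becomes a split monomorphism over $R'$, since its composition with $\widetilde N\to\widetilde R$ is $\sigma_i$. Denote its cokernel over $R'$ by $C_i(N)$. We have
$$\psi'(C_i(N))=\sy N_i.$$
Indeed, if $N\ne R$, then $C_i(N)$ is induced from a proper submodule of $T$ of class $\sy N_i$. If $N=R$, then $C_1(R)\cong E_2$ and $C_2(R)\cong E_1$.

We now work over $F$, where the class $\Fcal$ and the modules $C_i(N)$ are defined in the same way. As $A_F$ is hereditary, $\Tor_1(-,R'_F)$ vanishes on all submodules of $T_F$. So tensoring a series with $R'_F$ gives a filtration. By \eqref{shape}, its factors are projective, and hence it splits. Together with Lemma~\ref{models}(3), this shows that $V(R'_F)$ is generated by $E_1$, $E_2$, the image of $V(R_F)$, and the modules $C_i(N)$, where $N$ is a finitely generated right ideal of $R_F$ containing $x_i$.

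We apply Remark~\ref{criterion}. The modules $E_i$ are defined over $k$. The modules coming from $R_F$ are dealt with by Lemma~\ref{lattices}(1) and condition \eqref{H} for $R$. By symmetry, it remains to treat $C_1(N)$.

Lemma~\ref{lattices}(1) provides $L\in\proj R_O$ with $L_F=N$ and $x_1\in L\subseteq R_O$. The map $E_1\to L\otimes R'_O$ given by $x_1$ is again a split monomorphism. So its cokernel $C$ belongs to $\proj R'_O$, and $C_F=C_1(N)$. For $a\in\{0,1\}$, let $N_a\in\Lcal_1$ be the image of $L(a)\to R$, and let $Z_a$ be the kernel. Then $L(a)\cong N_a\oplus Z_a$, and \eqref{split} gives
$$\psi'(C(a))=\sy{N_a}_1+\psi(Z_a).$$
Let $N'\in\Lcal_2$. The $R_O$-module $G=\big(L\oplus(N'\otimes_kO)\big)/(x_1,x_2)R_O$ is projective, because the sum map sends $(x_1,x_2)$ to $1$. By \eqref{split} and \eqref{cap}, we have $G(a)\cong(N_a\cap N')\oplus Z_a$. Hence
$$\ev\big(\sy{N_a}_1+\psi(Z_a)+\sy{N'}_2\big)=\psi(G(a)),$$
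and this is independent of $a$ by \eqref{H}. Since $N'$ was arbitrary, $\psi'(C(0))=\psi'(C(1))$ by the definition of $M'$. \qed

\section{Simple exchange rings}

We now combine Theorem~\ref{step} with Proposition~\ref{iso}.

\begin{TEO}\label{main}
There is a countable, simple, stably finite exchange $k$-algebra $S$ with the following property: for every $n\ge1$ there is a matrix in $\GL_{n+1}(S)$ whose class in $K_1(S)$ is not represented by any matrix in $\GL_n(S)$.
\end{TEO}

\begin{proof}
\emph{Step 1: the construction.} We build a sequence of admissible pairs $(R_j,\psi_j)$ with values in $M_j$, together with compatible homomorphisms $R_j\to R_{j+1}$ and rank-preserving homomorphisms $M_j\to M_{j+1}$. We start with $R_0=k$ and $M_0=\N$, where $\psi_0$ and $\rho$ are the identity. Let $p\in R_j$ be the image of $1\in R_0$, and let $P=pR_j$. This module has rank $1$. Each step is one of the following operations.
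\begin{enumerate}
\item[(a)] Given $n\ge1$, adjoin two modules $A_n,B_n$ of rank $0$ and an isomorphism $\theta_n:P^{n+1}\oplus A_n\to P^{n+1}\oplus B_n$, as in Proposition~\ref{iso}.
\item[(b)] Given $E\in\proj R_j$ of rank $s>0$, choose $m$ such that $ms$ exceeds $1$ and all the integers $n$ used so far in (a). Adjoin a module $D$ of rank $ms-1$ and an isomorphism $P\oplus D\cong E^m$, as in Proposition~\ref{iso}.
\item[(c)] Given $x\in pR_jp$, apply Theorem~\ref{step} if its assumption holds. Otherwise do nothing.
\end{enumerate}
All our algebras are countable. So we can arrange that (a) is carried out for $n=1,2,\dots$ in this order, and that every $E$ and every $x$ occurring at some stage is treated at a later stage.

We claim that, at every stage $j$ at which $A_n$ and $B_n$ are present,
\begin{equation}\label{keep}
\psi_j(P^n\oplus A_n)+z\ne\psi_j(P^n\oplus B_n)+z\qquad\text{for all $z\in M_j$ of rank $0$.}
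\end{equation}
Both sides have rank $n$. When $A_n$ and $B_n$ are introduced, the new relation has rank $n+1$. By Proposition~\ref{iso}(2), we may then compare the two sides in $M_{j-1}\oplus\N^2$, where they are distinct. Later operations (a) and (b) also impose relations of rank greater than $n$. So after such an operation, an equality in \eqref{keep} would already hold in $M_{j-1}\oplus\N^r$, and projecting to $M_{j-1}$ would give an equality at the previous stage. Finally, operation (c) preserves \eqref{keep}, because it embeds $M_{j-1}$ in $M_j$ and creates no new elements of rank $0$. This proves the claim.

Let $\Pcal$ be the direct limit of the categories $\proj R_j$. It is an additive category with split idempotents, and its objects have an additive rank. Call an object \emph{null} if its rank is $0$. The morphisms that factor through a null object form an ideal of $\Pcal$. Let $\overline\Pcal$ be the factor category, and set
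$$S_0=\End_{\overline\Pcal}(P),\qquad J=J(S_0),\qquad S=S_0/J.$$
Since $P$ is not a summand of a null object, $S_0\ne0$.

\smallskip
\emph{Step 2: $S$ is a simple exchange ring.} Let $\bar x\in S_0$, and consider the stage $j$ at which a representative $x$ is treated by (c). We claim that there is an idempotent $\bar g\in\bar xS_0$ with $1-\bar g\in(1-\bar x)S_0$, whose image in $\overline\Pcal$ is isomorphic to an object $E$ of $\Pcal$.

Suppose that Theorem~\ref{step} is applied, and let $e$ be the resulting idempotent. Then $e=pe$. Hence $g=ep$ is an idempotent of $pR_{j+1}p$, with $g\in xR_{j+1}p$ and $p-g\in(p-x)R_{j+1}p$. We take $E=gR_{j+1}$.

Otherwise $N\cap N'$ is null for some $N\in\Lcal_1$ and $N'\in\Lcal_2$. By \eqref{cap}, the sum map $N\oplus N'\to R_j$ is then invertible in $\overline\Pcal$, with inverse $(x,1-x)$. So $\bar x$ is itself an idempotent, with image $N$. We take $\bar g=\bar x$ and $E=N$. This proves the claim. In particular, $S_0$ and $S$ are exchange rings.

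Now let $\bar x$ belong to a proper ideal of $S_0$. If $E$ had positive rank, then $P$ would be a summand of some $E^m$ by (b), and we would get $1\in S_0\bar gS_0\subseteq S_0\bar xS_0$. So $E$ is null. Hence $\bar g=0$, and $1-\bar x$ is right invertible. Thus every proper ideal of $S_0$ is contained in $J$, and $S$ is simple.

\smallskip
\emph{Step 3: $S$ is stably finite.} Let $u\in M_n(S_0)$ be left invertible. Lift $u$ and its left inverse to endomorphisms $y$ and $y'$ of $P^n$ in $\Pcal$. Then $1-y'y=\beta\alpha$, where $\alpha:P^n\to Z$ and $Z$ is null. So $(y,\alpha):P^n\to P^n\oplus Z$ is a split monomorphism. Its complement $Z'$ is null, because the rank is additive. We thus obtain an isomorphism
\begin{equation}\label{eta}
\eta:P^n\oplus Z'\to P^n\oplus Z
\end{equation}
in $\Pcal$ which induces $u$ in $\overline\Pcal$. In particular, $u$ is invertible. So $S_0$ is stably finite. Invertibility on either side lifts modulo the radical, so $S$ is stably finite too.

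\smallskip
\emph{Step 4: the group $K_1(S_0)$.} The isomorphism $\theta_n$ induces a matrix $U\in\GL_{n+1}(S_0)$. Suppose that $U$ has the same class in $K_1(S_0)$ as some $u\in\GL_n(S_0)$, and choose $\eta$ as in \eqref{eta}.

For large $m$, the stabilizations of $U$ and $u$ in $\GL_m(S_0)$ differ by a product of elementary matrices. Such a product lifts to an automorphism of $P^m$ in $\Pcal$. Composing it with suitable stabilizations of $\theta_n$ and $\eta^{-1}$, we get an isomorphism
$$\zeta:P^m\oplus(A_n\oplus Z)\to P^m\oplus(B_n\oplus Z')$$
which induces the identity of $P^m$ in $\overline\Pcal$. Hence
$$\zeta=\begin{pmatrix}1-\delta\gamma&\zeta_{12}\\ \zeta_{21}&\zeta_{22}\end{pmatrix},$$
where $\gamma:P^m\to W$ and $\delta:W\to P^m$ for some null object $W$. Consider the morphism
$$\begin{pmatrix}1&\zeta_{12}&\delta\\ \zeta_{21}&\zeta_{22}&0\\ \gamma&0&1\end{pmatrix}:\ P^m\oplus(A_n\oplus Z)\oplus W\longrightarrow P^m\oplus(B_n\oplus Z')\oplus W.$$
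It is invertible, since its Schur complement with respect to the lower right entry is $\zeta$. So its Schur complement with respect to the upper left entry is an isomorphism $A_n\oplus Z\oplus W\cong B_n\oplus Z'\oplus W$. Adding $P^n$ and using \eqref{eta}, we obtain
$$P^n\oplus A_n\oplus(Z\oplus W)\cong P^n\oplus B_n\oplus(Z\oplus W).$$
This isomorphism exists over some $R_j$, which contradicts \eqref{keep}.

\smallskip
\emph{Step 5: the group $K_1(S)$.} Suppose that the image of $U$ in $\GL_{n+1}(S)$ has the same class in $K_1(S)$ as a matrix in $\GL_n(S)$. Lift the latter to $u\in\GL_n(S_0)$. Elementary matrices lift to $S_0$, so $[U]-[u]\in K_1(S_0)$ is represented by a matrix congruent to the identity modulo $J$. Such a matrix can be diagonalized by elementary operations, so its class is the class of a unit of $S_0$. Thus $[U]$ is represented in $\GL_n(S_0)$, which contradicts Step 4.
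\end{proof}

\begin{COR}
The simple exchange ring $S$ of Theorem~\ref{main} has the following properties.
\begin{enumerate}
\item The map $\GL_n(S)\to K_1(S)$ is not surjective for any $n$.
\item For every $n\ge2$, some matrix in $\GL_n(S)$ cannot be diagonalized by elementary operations, even after adding an identity block.
\item $S$ has infinite stable rank and is not separative.
\end{enumerate}
\end{COR}

\begin{proof}
Statement (1) is immediate, and (2) holds because the class of an invertible diagonal matrix is the class of a unit. If the stable rank of $S$ were at most $n$, then $\GL_n(S)\to K_1(S)$ would be surjective. If $S$ were separative, then $\GL_1(S)\to K_1(S)$ would be surjective by \cite{AGOR}.
\end{proof}

\begin{REM}
The construction relies on the fact that an exchange idempotent can be obtained by adjoining free maps and inverting one morphism, so that all the algebras $R_j$ remain hereditary. Adjoining a quasi-inverse of $x$ is not an operation of this kind. For this reason the method does not produce a von Neumann regular ring.
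\end{REM}

\end{document}
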